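\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Phase reduction for all times on an infinite lattice]{Phase Reduction for All Times in Infinite Lattices of Noisy Oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

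\begin{abstract}
We consider noisy phases on $\bbZ^d$ with a monotone nearest-neighbor coupling. The dynamics need not be reversible or linearizable, and no invariant measure is assumed to be known. We show that for $d\geq3$, if the noise is small or the coupling is close to linear, the whole lattice is described for all times by one phase that turns at constant speed. The local deviations from this phase have exponential moments bounded uniformly in time, and they converge to a stationary field. This establishes the smooth phase predicted by Kardar--Parisi--Zhang theory for models that have no Cole--Hopf transformation. It also gives noise induced periodic behavior in a system with short range interactions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Phase reduction and escape in infinite volume}

A system with an attracting curve is often replaced by the motion of one phase along that curve \cite{Kur}. In the presence of noise, such a description lasts only as long as the trajectory stays near the curve, and escapes are governed by large deviations \cite{FW}. Poquet \cite{P} considered a gradient flow in $\bbR^n$ with a curve of stationary points, subject to a small non-reversible perturbation. He proved that the optimal escape paths from a stable point follow the perturbed curve, and that the reduced equation gives their cost up to a small error. His proof rests on a spectral gap transverse to the curve, and he singles out infinite-dimensional systems as the relevant next case.

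The infinite systems behind this question are populations of interacting oscillators. With mean field interactions the gap is still present, and phase reduction explains how noise can create a collective rhythm \cite{GPPP,GP}, a phenomenon that goes back to \cite{Sch}. When the units sit on $\bbZ^d$ and see only their neighbors, the gap closes. Moreover, every rare fluctuation takes place somewhere at every instant. It is then unclear whether one phase can describe the system at large times, or whether the noise takes it arbitrarily far from the curve of synchronized states.

The expected answer comes from \cite{BGHJM,GMSB}. At large scales the local phase should follow the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}. Coherence should thus be lost for $d\leq2$, and should last forever for $d\geq3$ when the effective nonlinearity is weak. The proofs of the second statement that we know of use some exact structure.
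\begin{itemize}
\item For reversible gradient models one has a Gibbs measure \cite{FS}. The rotating XY model of \cite{MS} is reversible in a rotating frame, and the rotating states of \cite{JK} are also built from Gibbs measures.
\item For the regularized KPZ equation and for directed polymers, the Cole--Hopf transformation makes the dynamics linear \cite{IS,Bol,MU,DGRZ}.
\end{itemize}
For monotone models with neither structure, the variance bounds that we know of grow almost linearly in time \cite{Cha}.

The purpose of this paper is to prove the predicted coherence for a general class of monotone couplings, in every dimension $d\geq3$.

\subsection{Mathematical set-up and main result}

Let $\cN$ be the set of the $2d$ unit vectors of $\bbZ^d$, and write $\nabla u(x)=(u(x+\nu)-u(x))_{\nu\in\cN}$. We study the system
\begin{equation}\label{eq:main}
\dd u_t(x)=b\big(\nabla u_t(x)\big)\dd t+\sqrt\gep\dd B_t(x),\qquad x\in\bbZ^d,
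\end{equation}
where the $B(x)$ are independent two-sided Brownian motions. Unless stated otherwise, $u_0\equiv0$. We suppose that $b\in C^2(\bbR^{\cN})$ and that, for some $\gamma\geq1$ and $K\geq0$:
\begin{enumerate}
\item[(H1)] $\gamma^{-1}\leq\partial_\nu b\leq\gamma$ for all $\nu\in\cN$;
\item[(H2)] $|D^2b(p)[z,z]|\leq K|z|^2$ for all $p$ and $z$;
\item[(H3)] $b$ is invariant under the permutations and reflections of the axes of $\bbZ^d$.
\end{enumerate}
The main example is the pair coupling
\begin{equation}\label{eq:pair}
b(p)=\sum_{\nu\in\cN}\Gamma(p_\nu),
\end{equation}
with $\gamma^{-1}\leq\Gamma'\leq\gamma$ and $\Gamma''$ bounded. If $\Gamma$ is odd, the drift is a gradient, and the constant configurations form a curve of stationary points. The even part of $\Gamma$ is the non-reversible perturbation.

\begin{theorem}\label{th:main}
Let $d\geq3$. There exist $\sigma_0,c,C>0$, depending only on $d$ and $\gamma$, such that the following holds whenever $K\sqrt\gep\leq\sigma_0$.
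\begin{enumerate}
\item There exists $v\in\bbR$ such that, for all $t\geq0$ and $x\in\bbZ^d$,
\begin{equation}\label{eq:th1}
\bbE\sup_{t\leq r\leq t+1}\exp\Big(\frac{c}{\sqrt\gep}\,|u_r(x)-vr|\Big)\leq C .
\end{equation}
\item There exists an adapted field $(\phi_t(x))_{t\in\bbR,x\in\bbZ^d}$, stationary in space and time jointly with the noise, such that $vt+\phi_t$ solves \eqref{eq:main} and
\begin{equation}\label{eq:th2}
\big\|u_t(x)-vt-\phi_t(x)\big\|_{L^2(\bbP)}\leq C\sqrt\gep\,(1+t)^{-1/50}.
\end{equation}
\item If $\tilde u$ solves \eqref{eq:main} from a deterministic initial condition that tends to $\psi\in\bbR$ at infinity, then $\tilde u_t(x)-\psi-vt-\phi_t(x)\to0$ in $L^2(\bbP)$.
\end{enumerate}
\end{theorem}

The lattice thus reduces for all times to the phase $\psi+vt$. In terms of the escape problem, let $\tau$ be the first time at which $|u_t(x)-vt|$ exceeds $H$ at one of $N$ given sites. Then \eqref{eq:th1} gives
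\[
\bbP(\tau\leq t)\leq CN(t+1)\,e^{-cH/\sqrt\gep}.
\]
The condition $d\geq3$ is needed: for $d\leq2$ the variance of $u_t(x)$ is unbounded even when $b$ is linear.

The speed of the phase can be computed in the two regimes covered by the theorem.

\begin{cor}\label{cor:speed}
Let $d\geq3$ and let $b$ be given by \eqref{eq:pair}.
\begin{enumerate}
\item If $\Gamma$ is fixed and $\Gamma(0)=0$, then as $\gep\to0$
\[
v=\frac{\Gamma''(0)}{2\Gamma'(0)}\,\gep+o(\gep).
\]
Moreover $\bbE e^{iu_t(x)}=\mathsf r\,e^{ivt}+O(t^{-1/50})$ as $t\to\infty$, with $|\mathsf r|\geq1-C\gep$.
\item If $\gep$ is fixed and $\Gamma(r)=r+\delta G(r)$, with $G$, $G'$ and $G''$ bounded, then as $\delta\to0$
\[
v=2d\,\delta\,\bbE G(\xi)+O(\delta^{3/2}),
\]
where $\xi$ is a centered Gaussian variable of variance $\gep/(2d)$.
\end{enumerate}
\end{cor}

In (1) the synchronized states do not move in the absence of noise. If $\Gamma''(0)\neq0$, any small noise makes them turn coherently. Modulo a global shift by $2\pi$, the law of $u_t$ then approaches a non-constant periodic orbit of period $2\pi/|v|$. Statement (2) is the counterpart of the reduced drift in \cite{P}: the perturbation is averaged over the stationary state of the reversible system.

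We point out the limits of these results. Hypothesis (H1) excludes periodic couplings, and hence phase slips. We also use the invariance of \eqref{eq:main} under adding a constant to $u$, so the on-site potentials of \cite{GPPP} are not covered. We do not prove a Gaussian scaling limit. Neither the exponent $1/50$ nor the bound on the escape time is expected to be sharp.

\medskip

To see why the dimension matters, note that a small change of $u$ is transported by a random walk running backward in time. If this walk is diffusive, the noise of age $n$ contributes about $\gep n^{-d/2}$ to the variance, which is summable for $d\geq3$. The difficulty is that the jump rates of the walk are functions of $u$. The walk and the field must therefore be controlled together.

Several ingredients of the proof have earlier sources. The backward walk is used for general growth models in \cite{Cha}. Propagating diffusivity from scale to scale is the method of \cite{BK,SZ}, where the environment is given in advance. Combining Gaussian concentration around a typical set with a convexity inequality is an idea of Talagrand, applied to polymers in \cite{CH}.

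\section{Preliminary results of comparison type}

\subsection{Normalization and backward walk}

Let $\sigma\in(0,1]$ be a small constant, to be chosen in terms of $d$ and $\gamma$. Set $\sigma_0=\sigma/\gamma$ and $\Lambda=\sigma/\sqrt\gep$, so that $\Lambda\geq K\gamma$. We replace $u_t$ by $\Lambda(u_t-b(0)t)$ and $b$ by $\Lambda(b(\cdot/\Lambda)-b(0))$. The noise then has amplitude $\sigma$, we have $b(0)=0$, (H1) and (H3) are unchanged, and
\begin{equation}\label{eq:hess}
|D^2b(p)[z,z]|\leq\sum_\nu\partial_\nu b(p)\,z_\nu^2 .
\end{equation}
We keep this normalization until the end of Subsection \ref{sec:proofth}. The constants $C$ depend on $d$ and $\gamma$, but not on $\sigma$.

Since the drift is Lipschitz, the solution is a function of the noise path $\beta=\sigma B$. It is defined for every continuous path that is $o(|x|)$ uniformly on bounded time intervals. All solutions below have this growth. Picard iteration gives
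\begin{equation}\label{eq:picard}
\sup_{t\leq n}|u_t(0)|\leq C_n\sum_ye^{-|y|}\sup_{t\leq n}|\beta_t(y)| .
\end{equation}
For $h\in L^2(\bbR;\ell^2(\bbZ^d))$, with norm $\|h\|$, we write $\beta+h$ for the noise with increments $\dd\beta_t+h_t\dd t$.

Given a solution $u$ and a point $a=(t,x)$, consider the walk that starts from $x$ at time $t$ and runs backward in time. At time $r$ it jumps from $y$ to $y+\nu$ at rate $\partial_\nu b(\nabla u_r(y))$. We write $\bP_a$ and $\bE_a$ for its law and expectation given $u$. We denote by $S_n$ its displacement at \emph{depth} $n$, that is at time $t-n$, and by $Z(a;s,y)$ its probability of being at $y$ at time $s$. Thus $Z$ is the fundamental solution of $\partial_tw=\mathcal L_tw$, where
\[
\mathcal L_tw(x)=\sum_\nu\partial_\nu b(\nabla u_t(x))\,\big(w(x+\nu)-w(x)\big).
\]

Two elementary facts will be used often. The first is the \emph{jump bound}: the number of jumps up to depth $n$ is dominated by a Poisson variable of mean $2d\gamma n$. The second is the \emph{maximum principle}: the difference of two solutions with the same noise solves a linear equation of the above type, with rates in $[\gamma^{-1},\gamma]$. It is therefore an average of its earlier values under a walk that obeys the jump bound.

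\subsection{Comparison of two solutions}

The following inequality replaces the Cole--Hopf transformation. It controls the nonlinear response by the walk of only one of the two solutions.

\begin{lemma}\label{lem:CH}
Let $u$ and $u'$ be solutions on $[s,t]$ with noises $\beta$ and $\beta+h$. Let $\eta=u'-u$ and let $Z$ be the kernel of $u$. Then, for $a=(t,x)$ and both signs,
\[
e^{\pm\eta(a)}\leq\sum_yZ(a;s,y)e^{\pm\eta_s(y)}+\int_s^t\sum_yZ(a;r,y)|h_r(y)|e^{|\eta_r(y)|}\dd r .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hess}, the functions $w\mapsto\pm b(\pm\log w)$ are concave on $(0,\infty)^{\cN}$. They lie below their tangent planes, so
\[
\pm\big(b(p+z)-b(p)\big)\leq\sum_\nu\partial_\nu b(p)\,(e^{\pm z_\nu}-1).
\]
Hence $w=e^{\pm\eta}$ satisfies $\partial_tw\leq\mathcal L_tw+|h|w$. We conclude by Duhamel's formula, which applies because $w=e^{o(|x|)}$.
\end{proof}

We write $|\cdot|_1$ for the norm of $\ell^1(\bbZ^d)$.

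\begin{lemma}\label{lem:TV}
Suppose in addition that $u_0=u'_0=0$, and set
\[
\omega(a)=\int_0^t\sum_yZ(a;r,y)|h_r(y)|e^{|\eta_r(y)|}\dd r .
\]
Then $e^{|\eta(a)|}\leq1+\omega(a)$. Moreover, for all $s\in[0,t]$, the kernel $Z'$ of $u'$ satisfies
\[
|Z'(a;s,\cdot)-Z(a;s,\cdot)|_1\leq6\sqrt{\omega(a)} .
\]
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{lem:CH}. For the second, let $|f|\leq1$ and $0<\theta\leq1$, and write $Zf=\sum_yZ(a;s,y)f(y)$. Let $u''$ be the solution with noise $\beta+h$ started from $u'_s+\theta f$ at time $s$. By the maximum principle, $|u''-u'|\leq1$.

Lemma \ref{lem:CH} for the pair $(u',u'')$, with the minus sign, gives
\[
(u''-u')(a)\geq-\log Z'(e^{-\theta f})\geq\theta Z'f-\theta^2 .
\]
Next apply it to the pair $(u,u'')$. Using $e^{\eta_s}\leq1+\omega(s,\cdot)$ and the Markov property, we get
\[
e^{(u''-u)(a)}\leq Z(e^{\theta f})+e\,\omega(a)\leq1+\theta Zf+\theta^2+3\omega(a).
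\]
Since $|\eta(a)|\leq\omega(a)$, the two bounds give $Z'f-Zf\leq2\theta+4\omega(a)/\theta$. If $0<\omega(a)\leq1$, take $\theta=\sqrt{\omega(a)}$. If $\omega(a)=0$, let $\theta\to0$. If $\omega(a)>1$, the claim is trivial.
\end{proof}

\subsection{Restarting from a flat configuration}

We set
\[
m(t)=\bbE u_t(0),\qquad X_t=u_t-m(t),\qquad A_t=\bbE e^{|X_t(0)|},
\]
and, for integers $n\geq1$,
\[
V_n=\sup_{n-1\leq t\leq n}e^{|X_t(0)|}.
\]
Let $u^s$ be the solution started from $0$ at time $s$, let $Z^s$ be its kernel, and let $X^s_t=u^s_t-m(t-s)$. Define $V_n^s$ as $V_n$, with $X^s$ in place of $X$. We write $\|\cdot\|_p$ for the norm of $L^p(\bbP)$.

\begin{lemma}\label{lem:restart}
For $0\leq s\leq t$,
\begin{equation}\label{eq:quasi}
|m(t)-m(s)-m(t-s)|\leq\log A_s .
\end{equation}
For integers $0\leq s<n$,
\begin{equation}\label{eq:restart}
V_n\leq A_s\,V_n^s\sum_y\pi(y)e^{|X_s(y)|},
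\end{equation}
where $\pi\geq0$ depends only on the noise after time $s$ and satisfies $\sum_y\pi(y)\leq C$ and $\sum_y|y|\pi(y)\leq C(n-s)$. In particular, for $s\geq1$ and $p\geq1$,
\begin{equation}\label{eq:submult}
\|V_n\|_p\leq CA_s\|V_{n-s}\|_p\|V_s\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:CH} with $h=0$ gives
\[
\exp\big(\pm(u_t(0)-u^s_t(0)-m(s))\big)\leq\sum_yZ^s(t,0;s,y)e^{|X_s(y)|}.
\]
Since $Z^s$ is independent of $X_s$, Jensen's inequality yields \eqref{eq:quasi}. For $t\in[n-1,n]$, the jump bound gives
\[
Z^s(t,0;s,y)\leq\pi(y):=C\sum_ze^{-|z|}Z^s(n-1,z;s,y),
\]
and \eqref{eq:restart} follows. For \eqref{eq:submult}, condition on the noise after time $s$ and use Minkowski's inequality.
\end{proof}

\subsection{Gaussian concentration}

Let $\Phi$ be the standard normal distribution function. The Gaussian isoperimetric inequality \cite{Bor} states that
\[
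\bbP\big(\{\beta+h:\ \beta\in\cA,\ \|h\|\leq r\}\big)\geq\Phi\big(\Phi^{-1}(\bbP(\cA))+r/\sigma\big).
\]
If $\bbP(\cA)\geq1/4$, the set on the left therefore has probability at least
\begin{equation}\label{eq:borell}
1-2e^{-r^2/(4\sigma^2)}.
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\cA$ and $\cB$ be events with $\bbP(\cA)\geq3/4$, and let $F$ be a random variable. Suppose that $|F(\beta+h)-F(\beta)|\leq\kappa$ whenever $\beta\in\cA$, $\beta+h\in\cB$ and $\|h\|\leq r$. Then, for every median $\bar F$ of $F$,
\[
\bbP(|F-\bar F|>\kappa)\leq\bbP(\cB^c)+4e^{-r^2/(4\sigma^2)}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:borell} to $\cA\cap\{F\leq\bar F\}$ and to $\cA\cap\{F\geq\bar F\}$.
\end{proof}

\section{Good blocks and backward walk}\label{sec:walk}

This section is deterministic. We fix $\alpha=10^{-4}$ and $D_0=2\partial_\nu b(0)$, which does not depend on $\nu$ by (H3). A \emph{block} is a triple $(t,x,\ell)$ with $x\in\bbZ^d$ and integers $1\leq\ell\leq t$. It stands for the walk started from $(t,x)$ and run to depth $\ell$. We suppose given numbers $D_{t,\ell}\in[D_0/2,2D_0]$, which will be chosen in Section \ref{sec:proof}.

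\begin{definition}
The block $(t,x,\ell)$ is \emph{good} if, for all $i,j\leq d$,
\begin{equation}\label{eq:g1}
|\bE_{(t,x)}S_\ell|\leq\ell^{0.49},\qquad
|\bE_{(t,x)}S^i_\ell S^j_\ell-D_{t,\ell}\,\ell\,\delta_{ij}|\leq\ell^{0.99},
\end{equation}
and if, for all $x'$ with $|x'-x|\leq\ell^{0.4}$,
\begin{equation}\label{eq:g2}
|Z(t,x';t-\ell,\cdot)-Z(t,x;t-\ell,\cdot)|_1\leq\ell^{-0.01}.
\end{equation}
The environment is \emph{$\rho$-regular} at a point $(t_*,x_*)$ if all the blocks with
\[
t_*-\rho\leq t\leq t_*-1,\qquad|x-x_*|\leq\rho^2,\qquad\ell\geq\rho^{3\alpha}
\]
are good.
\end{definition}

Nothing is required of the last unit of time before $t_*$. This is what will allow an induction on time.

Below, $\rho$ is large, and \emph{negligible} means $O(\rho^{-k})$ for every $k$. In a regular environment we only consider walks that start within $\rho^2/2$ of $x_*$ and run during $[t_*-\rho,t_*]\cap\bbR_+$. By the jump bound, they leave the ball of radius $\rho^2$ with negligible probability, and we include this event in the negligible errors. Since $\bE|S_n|^4\leq Cn^4$ for $n\geq1$, events of negligible probability do not affect the first two moments.

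\begin{lemma}\label{lem:tail}
Let $t$ and $n$ be integers with $\rho^{9\alpha}\leq n\leq\rho$. Suppose that
\begin{equation}\label{eq:tight}
\bP_{(t',x')}(|S_k|>C_1\sqrt n)\leq1/4
\end{equation}
for all integers $t-n\leq t'-k\leq t'\leq t$ and all $x'$ with $|x'-x|\leq n^{1.1}$. Then $\bP_{(t,x)}(|S_n|>n^{1/2+\alpha})$ is negligible.

Moreover, there is a constant $C_1$ such that, in a $\rho$-regular environment, \eqref{eq:tight} holds with $C_1/2$ and $1/8$ in place of $C_1$ and $1/4$.
\end{lemma}

\begin{proof}
Stop the walk at the first integer depth at which its displacement exceeds $2C_1\sqrt n$. By \eqref{eq:tight} and the Markov property, this happens by depth $n$ with probability at most $1/3$, up to a negligible error. The same bound holds from each later starting point. Outside a negligible event, the walk stays within $n^{1.1}$ of $x$ and moves less than $\sqrt n$ in each unit of time. To reach distance $n^{1/2+\alpha}$ it must then make $n^\alpha/C$ such exits in succession. This proves the first claim.

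For the second claim, use the jump bound if $k\leq n^{1/3}+1$. Otherwise, after one unit of time, the walk crosses a good block of length $k-1$, and we apply Chebyshev's inequality with \eqref{eq:g1}.
\end{proof}

Let $g_\lambda$ be the centered Gaussian density on $\bbR^d$ with covariance $\lambda I$.

\begin{lemma}\label{lem:CLT}
Suppose that the environment is $\rho$-regular. Let $t\leq t_*-1$ and $n$ be integers, and let $\rho^{10\alpha}\leq\lambda_0\leq n\leq\rho$. There exists $\lambda\in[n/C,Cn]$ such that, for all starting points $x$ and all $y\in\bbR^d$,
\[
\bE_{(t,x)}\,g_{\lambda_0}(x+S_n-y)=\big(1+O(\lambda_0^{-1/300})\big)\,g_\lambda(x-y)
\]
up to a negligible additive error.
\end{lemma}

\begin{proof}
Starting from time $t-n$, cut $[t-n,t]$ into consecutive intervals with integer lengths $\ell_k\in[\lambda_k^{0.99}/2,2\lambda_k^{0.99}]$. Here $\lambda_{k+1}=\lambda_k+D_k\ell_k$, and $D_k$ is the number $D_{\cdot,\cdot}$ of the $k$-th interval. Let $S$ be the displacement in one of the corresponding blocks. We claim that, up to a negligible error,
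\begin{equation}\label{eq:onestep}
\bE\,g_{\lambda_k}(z+S)=\Big(1+O\Big(\frac{\ell_k}{\lambda_k}\lambda_k^{-1/300}\Big)\Big)\,g_{\lambda_{k+1}}(z),\qquad z\in\bbR^d .
\end{equation}

We drop the index $k$. By Lemma \ref{lem:tail} we may suppose that $|S|\leq\ell^{1/2+\alpha}$. If $|z|>\lambda^{1/2+\alpha}$, both sides of \eqref{eq:onestep} are negligible. Otherwise, on the segment $[z,z+S]$, the derivatives of $g_\lambda$ of order $j\leq4$ are bounded by $C\lambda^{j(\alpha-1/2)}g_\lambda(z)$. Taylor's formula, \eqref{eq:g1} and $\partial_\lambda g=\frac12\Delta g$ then bound the relative error by a constant times
\[
\ell^{0.49}\lambda^{\alpha-1/2}+\ell^{0.99}\lambda^{2\alpha-1}+\ell^{3/2+3\alpha}\lambda^{3\alpha-3/2}+\ell^2\lambda^{4\alpha-2}.
\]
Each of these terms is at most $C(\ell/\lambda)\lambda^{-0.004}$, which proves \eqref{eq:onestep}.

We now iterate \eqref{eq:onestep} with the Markov property, using
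\[
\sum_k\ell_k\lambda_k^{-1-1/300}\leq C\lambda_0^{-1/300}. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:green}
Suppose that the environment is $\rho$-regular at $a=(t_*,x_*)$.
\begin{enumerate}
\item For all real $n$ with $0\leq n\leq\min(\rho,t_*)$,
\[
\max_yZ(a;t_*-n,y)\leq C\rho^{15\alpha}(1+n)^{-3/2}.
\]
\item Suppose that $\rho=\ell^2$. If $t\leq t_*-1$ is an integer, $|x-x'|\leq3\ell^{0.4}$ and $t-s\geq\ell/2$, then
\[
|Z(t,x;s,\cdot)-Z(t,x';s,\cdot)|_1\leq\ell^{-1/20}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\lambda_0=\rho^{10\alpha}$. The bound is trivial for $n\leq2\lambda_0$. Otherwise, bound the indicator function of $y$ by $g_{\lambda_0}(\cdot-y)/g_{\lambda_0}(0)$. Between integer times, Lemma \ref{lem:CLT} then bounds the kernel by $C(\lambda_0/n)^{d/2}$, up to a negligible error, and $d\geq3$. By the jump bound, the short intervals left at both ends cost only a constant factor.

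(2) Let $n\in[\ell^{0.8},\ell^{0.98}]$ be an integer. We first show that two walks started at the same integer time, at distance at most $n^{1/2-1/400}$, have laws at depth $2n$ within $Cn^{-1/400}$ of each other.

Let $|f|\leq1$. Let $F(z)$ be the expectation of $f$ at depth $2n$ for a walk that is at $z$ at depth $n$. By \eqref{eq:g2}, $F$ varies by at most $n^{-0.01}$ over distances $n^{0.4}$. Extend $F$ to $\bbR^d$ as a step function and set $\lambda_0=n^{3/4}$. Then $F=g_{\lambda_0}*F+O(n^{-0.01})$, and Lemma \ref{lem:CLT} gives
\[
\bE_{(t,x)}F(x+S_n)=(g_\lambda*F)(x)+O(n^{-1/400}).
\]
The function $g_\lambda*F$ has Lipschitz constant at most $Cn^{-1/2}$, which proves the claim.

The two walks can thus be coupled so that they coincide at depth $2n$, except with probability $Cn^{-1/400}$. When they do not, Lemma \ref{lem:tail} shows that they are within $n^{1/2+2\alpha}$ of each other, outside a negligible event. We can then try again with $n^{1.006}$ in place of $n$, because $1.006\,(1/2-1/400)>1/2+2\alpha$.

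Start with $n=\lceil\ell^{0.81}\rceil$ and make $30$ attempts. The total depth is less than $\ell/2$. All the attempts fail with probability at most $C\ell^{-30\cdot0.81/400}\leq C\ell^{-0.06}$.
\end{proof}

\section{Proof of Theorem \ref{th:main} and Corollary \ref{cor:speed}}\label{sec:proof}

\subsection{Sketch of the proof}

We prove two statements together, by induction on time: $X$ has a bounded exponential moment, and blocks are good with high probability.

If both hold up to time $T-1$, the walk of a typical noise spreads and forgets its starting point, by Section \ref{sec:walk}. Lemma \ref{lem:TV} then shows that a perturbation $h$ of the noise has little effect at all times not closely preceded by a large part of $h$. By \eqref{eq:borell}, nearly every noise is such a perturbation of a typical one. The drift and the covariance of a block are therefore concentrated around their medians, and (H3) shows that these medians have the required form.

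The exponential moment is sensitive to rare high peaks of $X$, and it needs a separate argument. We restart the solution at a time when the effect of $h$ has been diluted, and we allow the exponent of the moment to decrease slowly with time.

To make this precise, set
\[
Q=\frac{d+5}{\alpha},\qquad q=\frac{4Q+2d+4}{\alpha},\qquad q_T=q\Big(1+\frac1{\log(T+2)}\Big).
\]
Consider the walk with constant rates $D_0/2$. We fix $\ell_1\geq10$ such that this walk satisfies \eqref{eq:g2}, with right-hand side $\ell^{-0.01}/2$, for all $\ell\geq\ell_1$.

\begin{prop}\label{prop:ind}
If $\sigma$ is small enough, the following statements hold for all integers $T\geq1$.
\begin{enumerate}
\item[$(\mathrm M_T)$] $\|V_T\|_{q_T}\leq2$.
\item[$(\mathrm K_T)$] For each integer $\ell\in[\ell_1,T]$ there is a number $D_{T,\ell}$ with
\begin{equation}\label{eq:D}
\Big|\frac{D_{T,\ell}}{D_0}-1\Big|\leq\frac12-\frac1{\log\ell},
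\end{equation}
such that the block $(T,0,\ell)$ is good with probability at least $1-\ell^{-Q}$.
\end{enumerate}
\end{prop}

The thresholds $R_0,\ell_0,j_0,T_0,n_0$ that appear below depend only on $d$ and $\gamma$. The constant $\sigma$ is chosen after all of them.

\subsection{Preliminary results}

In this subsection we prove Proposition \ref{prop:ind}. By \eqref{eq:picard}, $(\mathrm M_n)$ holds for all $n\leq T_0$ if $\sigma$ is small. We fix $T$ and suppose that $(\mathrm M_n)$ and $(\mathrm K_n)$ hold for all $n<T$. Taking $s=T-1$ in \eqref{eq:submult}, we obtain the weaker bound
\begin{equation}\label{eq:weak}
\|V_n\|_{q_T}\leq C\qquad\text{for all }n\leq T .
\end{equation}

Given a reference time $t_o\leq T$ and a scale $R$, we set $\la a\ra=R+|t-t_o|+|x|$ for $a=(t,x)$, and
\[
Y_t=\sup\big\{e^{|X(a)|}\la a\ra^{-\alpha}:\ a\in[0,t]\times\bbZ^d\big\},\qquad\cY_R=\{Y_T\leq1\}.
\]
Let $\cG_R$ be the event that $\cY_R$ holds and that every block $(t,x,\ell)$ with $t\leq T-1$ and $\ell\geq\la(t,x)\ra^\alpha$ is good. By \eqref{eq:weak}, the statements $(\mathrm K_n)$ and union bounds, there is $R_0\geq\ell_1^{1/\alpha}$ such that for $R\geq R_0$
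\begin{equation}\label{eq:typical}
\|Y_T\|_{q_T}\leq C,\qquad\bbP(\cY_R^c)\leq R^{-2Q},\qquad\bbP(\cG_R^c)\leq2R^{-2}.
\end{equation}
On $\cG_R$, the environment is $\rho$-regular at each point $a$ of time at most $T$, for every $\rho\geq\la a\ra$. We take $R_0$ large enough for Section \ref{sec:walk} to apply.

A prime will indicate that a quantity is computed with the noise $\beta+h$.

\begin{lemma}\label{lem:quiet}
Let $\beta\in\cG_R$. For every $a=(t,x)$ with $t\leq T$,
\begin{equation}\label{eq:omega1}
\omega(a)\leq CY'_t\la a\ra^{10\alpha}\|h\| .
\end{equation}
Moreover, let $L\geq1$ be an integer and let $0\leq t_1\leq T$. There is a time $\tau\in[t_1-L^2,t_1]\cap\bbR_+$, with $\tau=0$ or $t_1-\tau\in\bbZ$, such that for all $x$
\begin{equation}\label{eq:omega2}
\omega(\tau,x)\leq CY'_\tau\la(\tau,x)\ra^{10\alpha}L^{-1/5}\|h\| .
\end{equation}
This time, which we call \emph{quiet}, depends only on $h$, $L$ and $t_1$.
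\end{lemma}

\begin{proof}
At points $z$ earlier than $a$ we have $e^{|\eta(z)|}\leq Y'_t\la z\ra^{2\alpha}$. Lemma \ref{lem:green}(1) with $\rho=\la a\ra+n$, together with the jump bound, gives
\[
\sum_yZ(a;t-n,y)^2\la(t-n,y)\ra^{4\alpha}\leq C\la a\ra^{19\alpha}(1+n)^{19\alpha-3/2}.
\]
Apply the Cauchy--Schwarz inequality separately to the depths $n\leq L$ and $n>L$. This yields
\[
\omega(a)\leq CY'_t\la a\ra^{10\alpha}\Big(\|h1_{[t-L,t]}\|+L^{-1/5}\|h\|\Big),
\]
and \eqref{eq:omega1} follows.

If $t_1\leq L^2$, take $\tau=0$. Otherwise, one of the $L$ times $\tau=t_1-iL$, $0\leq i<L$, satisfies $\|h1_{[\tau-L,\tau]}\|\leq L^{-1/2}\|h\|$. This gives \eqref{eq:omega2}.
\end{proof}

\begin{lemma}\label{lem:small}
We have $\bbE|X_t(0)|\leq C\sigma^{1/4}$ for all $t\leq T$, and $\bbP(V_T>3/2)\leq C\sigma^{1/4}$.
\end{lemma}

\begin{proof}
Take $t_o=t$ and $R=1/\sigma$. Apply Lemma \ref{lem:conc} with
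\[
F=X_t(0),\qquad\cA=\cG_R,\qquad\cB=\cY_R,\qquad r=\sqrt\sigma .
\]
By Lemma \ref{lem:TV} and \eqref{eq:omega1} we can take $\kappa=C\sigma^{1/2-10\alpha}$. The exceptional probability is at most $C\sigma^2$. With \eqref{eq:weak} we deduce that $\bbE|F-\bar F|\leq C\sigma^{1/4}$. Since $\bbE F=0$, the first bound follows.

Next, $|b(\nabla u)|\leq C|\nabla X|$. The equation and the first bound therefore give $\bbE\log V_T\leq C\sigma^{1/4}$, which implies the second bound.
\end{proof}

\begin{lemma}\label{lem:K}
$(\mathrm K_T)$ holds if $\sigma$ is small enough, uniformly in $T$.
\end{lemma}

\begin{proof}
Suppose first that $\ell\leq\ell_0$. By Lemma \ref{lem:small}, each jump rate is within $C\sigma^{1/4}$ of $D_0/2$ in $L^1(\bbP)$. As $\sigma\to0$, the quantities in \eqref{eq:g1} and \eqref{eq:g2} thus converge in probability to those of the walk with constant rates, uniformly in $T$. We take $D_{T,\ell}=D_0$.

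Now let $\ell>\ell_0$, with $\ell_0\geq R_0$ large. Take $t_o=T$, $R=\ell$ and $\rho=\ell^2$.

\smallskip
\emph{Stability of the block.} Let $\beta\in\cG_\ell$, $\beta+h\in\cY_\ell$ and $\|h\|\leq\ell^\alpha$. We use Lemma \ref{lem:quiet} with $L=\lfloor\ell^{1/6}\rfloor$. At a quiet time $\tau$, and for $\la(\tau,x)\ra\leq\ell^2$, we get
\begin{equation}\label{eq:omega3}
\omega(\tau,x)\leq C\ell^{21\alpha-1/30}\leq\ell^{-0.031}.
\end{equation}
By Lemma \ref{lem:TV}, it follows that for all $s\leq\tau$
\begin{equation}\label{eq:close}
|Z'(\tau,x;s,\cdot)-Z(\tau,x;s,\cdot)|_1\leq\ell^{-0.015}.
\end{equation}

A walk started at an integer time meets a quiet integer time, or time $0$, within depth $\ell^{1/3}+1$. Until then it moves less than $\ell^{0.4}/2$, outside a negligible event. This has two consequences.

First, \eqref{eq:close} and the second part of Lemma \ref{lem:tail} show that the perturbed environment satisfies \eqref{eq:tight} with $n=\ell$. In both environments, the event $|S_\ell|>\ell^{1/2+\alpha}$ therefore has negligible probability.

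Second, take a quiet time $\tau\in[T-1-\ell^{1/3},T-1]$. By \eqref{eq:close} and Lemma \ref{lem:green}(2), all the laws
\[
Z(T,x;T-\ell,\cdot)\quad\text{and}\quad Z'(T,x;T-\ell,\cdot),\qquad|x|\leq\ell^{0.4},
\]
are within $C\ell^{-0.015}$ of $Z(\tau,0;T-\ell,\cdot)$. Hence \eqref{eq:g2} holds for the noise $\beta+h$. Moreover, each of the variables
\begin{equation}\label{eq:functionals}
\ell^{-1/2}\,\bE_{(T,0)}S^i_\ell,\qquad\ell^{-1}\,\bE_{(T,0)}S^i_\ell S^j_\ell
\end{equation}
changes by at most $C\ell^{2\alpha-0.015}\leq\ell^{-0.014}$ when $\beta$ is replaced by $\beta+h$.

\smallskip
\emph{Concentration.} We apply \eqref{eq:borell} and Lemma \ref{lem:conc} with $r=\ell^\alpha$. Outside an event of probability at most
\[
C\ell^{-2Q}+Ce^{-\ell^{2\alpha}/4}\leq\ell^{-Q},
\]
the bound \eqref{eq:g2} holds and all the variables \eqref{eq:functionals} are within $\ell^{-0.014}$ of their medians. By (H3), $0$ is a median of the first moments and of the off-diagonal second moments. The diagonal second moments have a common median, which we take as $D_{T,\ell}$. Thus \eqref{eq:g1} holds as well.

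\smallskip
\emph{Proof of \eqref{eq:D}.} Cut $[T-\ell,T-1]$ into intervals with integer lengths $\ell_k\in[\ell^{0.99},2\ell^{0.99}]$, and let $D_k$ be their numbers $D_{\cdot,\cdot}$. Write the displacement as a martingale plus the sum of the conditional drifts of these blocks. On $\cG_\ell$, that sum is $O(\ell^{0.01+0.99\cdot0.49})=O(\ell^{0.496})$. Therefore
\[
\ell^{-1}\,\bE_{(T,0)}(S^1_\ell)^2=\frac{\sum_kD_k\ell_k}{\sum_k\ell_k}+O(\ell^{-0.004}).
\]
Since $\bbP(\cG_\ell)>1/2$, the median $D_{T,\ell}$ satisfies the same estimate. The $D_k$ satisfy \eqref{eq:D} at their own scales, so
\[
\Big|\frac{D_{T,\ell}}{D_0}-1\Big|\leq\frac12-\frac1{\log(2\ell^{0.99})}+C\ell^{-0.004}.
\]
This implies \eqref{eq:D} when $\ell_0$ is large.
\end{proof}

\begin{lemma}\label{lem:M}
$(\mathrm M_T)$ holds if $\sigma$ is small enough, uniformly in $T$.
\end{lemma}

\begin{proof}
We may suppose that $T>T_0$. Take $t_o=T$ and $R=R_0$, and write $p=q_T$. Set $r_j=2^j$ and $s_j=r_j^{20}+1$. Let $\cA_j$ be the set of noises $\beta+h$ with $\beta\in\cG_{R_0}$ and $\|h\|\leq r_j$. Up to a null set, $\{V_T>3/2\}$ is covered by the events
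\[
E_{j_0}=\cA_{j_0}\cap\{V_T>3/2\},\qquad E_j=\cA_j\setminus\cA_{j-1}\quad(j>j_0).
\]
By Lemma \ref{lem:small} and \eqref{eq:borell},
\begin{equation}\label{eq:Ej}
\bbP(E_{j_0})\leq C\sigma^{1/4},\qquad\bbP(E_j)\leq2e^{-r_j^2/(16\sigma^2)}\quad(j>j_0).
\end{equation}

Consider a noise in $E_j$. We drop the primes from the quantities computed with it. Apply Lemma \ref{lem:quiet} with $t_1=T-1$ and $L=r_j^{10}$, so that $L^{-1/5}\|h\|\leq r_j^{-1}$. Together with Lemma \ref{lem:TV}, this gives an integer $\tau\in[T-s_j,T-1]$, $\tau\geq0$, such that for all $y$
\[
e^{|X_\tau(y)|}\leq C\la(\tau,y)\ra^{11\alpha}\,(1+r_j^{-1}Y_\tau).
\]
We restart at time $\tau$. Since $s_j^{11\alpha}\leq Cr_j^{0.1}$, the inequality \eqref{eq:restart} yields, on $E_j$,
\begin{equation}\label{eq:stack}
V_T\leq Cr_j^{0.1}\max_\tau\,V_T^\tau\,(1+r_j^{-1}Y_\tau).
\end{equation}
The maximum runs over at most $s_j$ integers, so in $L^p$ it costs a factor $s_j^{1/p}\leq Cr_j^{1/2}$.

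For each fixed $\tau$, the variables $V^\tau_T$ and $Y_\tau$ are independent. Hence $\|V_T^\tau Y_\tau\|_p\leq C$, by \eqref{eq:weak} and \eqref{eq:typical}.

To bound $\|V^\tau_T1_{E_j}\|_p$ we use a slightly higher moment. Let $n=\min(s_j,T)$, $k=\lceil n^{0.95}\rceil$ and $p'=q_k$. If $j_0$ and $T_0$ are large, then $k<T$ and
\[
\frac1p-\frac1{p'}\geq\frac1{C\log n}\geq\frac1{Cj}.
\]
The induction hypothesis gives $\|V_i\|_{p'}\leq2$ for $i\leq k$. We have $T-\tau\leq n$ and $n/k\leq2r_j$, so repeated use of \eqref{eq:submult} gives $\|V^\tau_T\|_{p'}\leq C^{r_j}$. By H\"older's inequality and \eqref{eq:stack},
\[
\|V_T1_{E_j}\|_p\leq Cr_j^{0.6}\Big(C^{r_j}\,\bbP(E_j)^{1/(Cj)}+r_j^{-1}\Big).
\]

Choose $j_0$ so that the second terms sum to at most $1/4$ over $j\geq j_0$. By \eqref{eq:Ej}, the sum of the first terms tends to $0$ as $\sigma\to0$, uniformly in $T$. For small $\sigma$ we obtain $\|V_T\|_p\leq3/2+1/4+1/4=2$.
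\end{proof}

This completes the induction and proves Proposition \ref{prop:ind}. In particular, \eqref{eq:typical} and Lemmas \ref{lem:quiet} and \ref{lem:small} now hold for every $T$.

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proofth}

We have $A_t\leq2$ for all $t$. By \eqref{eq:quasi}, $m$ is additive up to an error $\log2$. Hence $v=\lim_{t\to\infty}m(t)/t$ exists, and
\begin{equation}\label{eq:mv}
|m(t)-vt|\leq\log2\qquad\text{for all }t\geq0 .
\end{equation}
Together with $(\mathrm M_T)$, this gives \eqref{eq:th1} once the normalization is undone.

For the convergence we compare solutions started at different times. For real $s'\leq s$, set
\[
F=u^{s'}-u^s,\qquad\tilde F=F-\bbE F=X^{s'}-X^s .
\]
By Proposition \ref{prop:ind}, all the moments of $\tilde F$ are bounded uniformly.

\begin{lemma}\label{lem:forget}
If $\sigma$ is small enough, then for all $s'\leq s$ and all real $n\geq2$,
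\[
\bbP\big(|\tilde F_{s+n}(0)|>n^{-1/50}\big)\leq n^{-Q}.
\]
\end{lemma}

\begin{proof}
For $n\leq n_0$ this follows from Lemma \ref{lem:small}. Let $n>n_0$, and suppose that the bound holds for $k=\lfloor n^{2/3}\rfloor$.

We use the events $\cY_n$ and $\cG_n$ for both $u^s$ and $u^{s'}$, with reference time $s+n$. Let $\cB$ be the intersection of the two events $\cY_n$. Let $\cA$ be the intersection of the two events $\cG_n$ with
\[
\Big\{\max_{|y|\leq n^2}|\tilde F_{s+k}(y)|\leq k^{-1/50}\Big\}.
\]
Then $\bbP(\cA)\geq3/4$ if $n_0$ is large.

Let $\beta\in\cA$, $\beta+h\in\cB$ and $\|h\|\leq n^\alpha$. Take a quiet time $\tau\in s+\bbZ$ in the interval $[s+n-n^{1/3}-2,\,s+n-1]$, and let $|y|\leq n^{0.4}$. The bound \eqref{eq:omega3}, applied to both solutions, gives
\[
|F'_\tau(y)-F_\tau(y)|\leq2n^{-0.031}.
\]
On $\cA$ and on $\cB$, the field $|\tilde F|$ is at most $2\alpha\log\la\cdot\ra$. The jump bound thus makes the contribution of distant sites negligible in what follows. Lemma \ref{lem:CH}, with $h=0$ and both signs, gives
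\[
F_\tau(y)-\bbE F_{s+k}(0)=\sum_zZ^s(\tau,y;s+k,z)\,\tilde F_{s+k}(z)+O(k^{-2/50}).
\]
By Lemma \ref{lem:green}(2), we deduce that $|F_\tau(y)-F_\tau(0)|\leq Cn^{-0.026}$. By the maximum principle, both $F_{s+n}(0)$ and $F'_{s+n}(0)$ are then within $Cn^{-0.026}$ of $F_\tau(0)$.

Lemma \ref{lem:conc} now shows that $F_{s+n}(0)$ is within $Cn^{-0.026}$ of its median, outside an event of probability $Cn^{-2Q}$. Since the moments of $\tilde F$ are bounded, the mean is within $Cn^{-0.026}$ of the median. This proves the lemma when $n_0$ is large.
\end{proof}

We now fix $\sigma$. Write $k=s-s'$ and
\[
\mu(k,n)=\bbE F_{s+n}(0)=m(n+k)-m(n).
\]
Let $2\leq n\leq n'\leq2n$. By the maximum principle, $F_{s+n'}(0)-\mu(k,n)$ is an average of $\tilde F_{s+n}$ under a walk that obeys the jump bound. Lemma \ref{lem:forget} and a union bound over $|y|\leq n^2$ give
\[
|\mu(k,n')-\mu(k,n)|\leq Cn^{-1/50}.
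\]
Summing over dyadic scales, we see that $\mu(k,n)$ has a limit as $n\to\infty$, reached at rate $n^{-1/50}$ uniformly in $k$. This limit is additive in $k$. By \eqref{eq:mv} it stays within $2\log2$ of $vk$, so it equals $vk$. Using Lemma \ref{lem:forget} once more, we obtain
\[
\big\|\big(u^{s'}_t(x)-v(t-s')\big)-\big(u^s_t(x)-v(t-s)\big)\big\|_2\leq C(1+t-s)^{-1/50}.
\]

We can therefore define
\[
\phi_t(x)=\lim_{s\to-\infty}\big(u^s_t(x)-v(t-s)\big)\qquad\text{in }L^2(\bbP).
\]
This field is adapted, and it is stationary jointly with the noise. Since $b$ is Lipschitz, we can pass to the limit in the equation, so $vt+\phi_t$ is a solution. Taking $s=0$ and $s'\to-\infty$ above gives \eqref{eq:th2}.

It remains to prove (3). The difference $\eta=\tilde u-\psi-u$ is bounded, by the maximum principle. By Lemma \ref{lem:CH},
\[
e^{|\eta_t(x)|}\leq\sum_yZ(t,x;0,y)e^{|\eta_0(y)|}.
\]
Lemma \ref{lem:green}(1) and \eqref{eq:typical} with $R=t$ show that $\max_yZ(t,x;0,y)\to0$ in probability. Since $\eta_0$ vanishes at infinity, $\eta_t(x)\to0$ in probability, and hence in $L^2(\bbP)$. \qed

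\subsection{Proof of Corollary \ref{cor:speed}}

We return to the original units and write $\nabla_\nu\phi=\phi_0(\nu)-\phi_0(0)$. By \eqref{eq:th1} and Fatou's lemma, $\|\phi_0(0)\|_p\leq C_p\sqrt\gep$ for all $p$. Stationarity gives $\bbE\nabla_\nu\phi=0$ and
\begin{equation}\label{eq:v}
v=\sum_\nu\bbE\,\Gamma(\nabla_\nu\phi).
\end{equation}

(1) Expanding \eqref{eq:v} to second order, we find
\[
v=\frac{\Gamma''(0)}2\sum_\nu\bbE(\nabla_\nu\phi)^2+o(\gep).
\]
Apply It\^o's formula to $\phi_t(0)^2$, whose mean is constant. After a summation by parts,
\[
0=\gep+2\,\bbE\Big[\phi_0(0)\Big(\sum_\nu\Gamma(\nabla_\nu\phi)-v\Big)\Big]=\gep-\Gamma'(0)\sum_\nu\bbE(\nabla_\nu\phi)^2+O(\gep^{3/2}).
\]
These two relations give the formula for $v$. The last claim follows from \eqref{eq:th2}, with $\mathsf r=\bbE e^{i\phi_0(0)}$ and $|\mathsf r|\geq1-\frac12\bbE\phi_0(0)^2$.

(2) The theorem applies for small $\delta$, with $\gamma=2$ and $K=|\delta|\,\|G''\|_\infty$. Let $\phi^0$ be the field that it gives for $\delta=0$. This field is Gaussian, and the identity above shows that $\nabla_\nu\phi^0$ has the law of $\xi$.

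By \eqref{eq:v}, $v=O(\delta)$. The stationary field $w=\phi-\phi^0$ therefore satisfies $\partial_tw=\Delta w+O(\delta)$, where $\Delta$ is the discrete Laplacian and the error term is uniformly bounded. Since $\bbE w_t(0)^2$ is constant,
\[
\sum_\nu\bbE(\nabla_\nu w)^2\leq C|\delta|\,\|w_0(0)\|_2=O(\delta).
\]
Finally, \eqref{eq:v} reads $v=\delta\sum_\nu\bbE G(\nabla_\nu\phi)$. As $G$ is Lipschitz, replacing $\phi$ by $\phi^0$ in this expression changes it by $O(\delta^{3/2})$. \qed

\end{document}
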